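\documentclass[leqno,12pt]{article}

\usepackage{amsmath,amssymb,algorithmic,cite}
\usepackage[margin=1.3in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newtheorem{alg}[equation]{Algorithm}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\par\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\conv}{\mathop{\rm conv}}

\begin{document}
\title{Alternating projections on nonconvex sets \\ cannot be accelerated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When two closed sets meet transversally at a small angle $\theta$, alternating projections gain each digit of accuracy in $O(\theta^{-2})$ iterations. Much faster methods exist for subspaces, manifolds, and semi-algebraic sets. We prove that none exists for general closed sets. In dimension twelve, with one set a hyperplane, no deterministic or randomized method using exact projections and constraint linearizations has a local linear rate better than $1-O(\theta^2)$. The same construction shows that gradient descent is optimal, up to constants, in dimension eleven, both under the Polyak--{\L}ojasiewicz inequality and for finding $\epsilon$-stationary points. In particular, the lower bound of order $\epsilon^{-2}$ for smooth nonconvex optimization holds in a fixed dimension.
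\end{abstract}
\medskip

\noindent{\bf Key words:} Alternating projections, Transversality, Linear convergence, Oracle complexity, Polyak--{\L}ojasiewicz inequality
\medskip

\noindent{\bf AMS Subject Classification:} 65K10, 68Q17, 90C26, 90C60

\section{The speed of nonconvex alternating projections}
Alternating projections converge linearly near any point where two closed sets meet transversally. Neither set need be convex, or regular in any other sense \cite{DIL}. Drusvyatskiy and Lewis \cite{DL} showed furthermore that, when one set is prox-regular, cheap inexact projections onto the other serve just as well. The drawback is the rate: if the sets meet at a small angle $\theta$, then each digit of accuracy can cost on the order of $\theta^{-2}$ iterations. For subspaces, over-relaxation reduces this cost to $\theta^{-1}$, and for smooth or semi-algebraic sets there are superlinear methods. We prove that no such improvement is possible for general closed sets.

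We study two problems, each built from a function $G \colon \R^{11} \to \R_+$ with $1$-Lipschitz gradient. The first is to find a point common to the sets
\begin{equation} \label{sets}
M = \{ (x,v) : G(x) \le v^2 \} \quad \mbox{and} \quad Q = \{ (x,v) : v=0 \}
\end{equation}
in $\R^{11} \times \R$. We allow any method of the following form, where $P_M(z)$ denotes the set of nearest points to $z$ in $M$.

\begin{alg}[General projection method] \label{method}
{\rm
\begin{algorithmic}
\STATE
\FOR{$k=1,2,3,\ldots$}
\STATE choose any query $z_k = (x_k,v_k)$, using earlier answers and random choices;
\STATE receive the answer $P_M(z_k)$, $G(x_k)$, $\nabla G(x_k)$;
\ENDFOR
\end{algorithmic}
}
\end{alg}

\noindent
The rule for choosing queries need only be measurable, and projections onto $Q$ are free. This format covers alternating and averaged projections, the Douglas--Rachford method, momentum and cutting-plane schemes, and the projections onto linearized constraints in \cite{DL}. We construct a random function $G$ for which the two sets meet at a single point $\bar z$, at angle at least $\theta$, and yet every method almost surely satisfies
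\[
\liminf_{k \to \infty} |z_k - \bar z|^{1/k} ~\ge~ 1 - C\theta^2,
\]
for an absolute constant $C$.

The second problem is simply to minimize $G$. Our function satisfies the Polyak--{\L}ojasiewicz inequality, and we deduce that no method improves on gradient descent by more than a constant factor. It also follows that finding a point where a smooth function has gradient of norm at most $\epsilon$ requires on the order of $\epsilon^{-2}$ queries, in dimension eleven. To our knowledge, both bounds were previously available only in dimensions growing with the number of queries \cite{CDHS,YFL}.

\section{Transversality and rates}
Our terminology follows \cite{VA}. For closed sets $M$ and $Q$ in a Euclidean space, we write $d_M$ for the distance function and $N_M$ for the limiting normal cone, and we measure infeasibility by the {\em residual}
\[
\rho(z) ~=~ d_M(z) + d_Q(z).
\]
Notice that $\rho(z) \le 2d_{M \cap Q}(z)$, and that $\rho(z) \ge d_Q(z')$ for every point $z' \in P_M(z)$.

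\begin{defn}
{\rm
The sets $M$ and $Q$ {\em meet at angle at least} $\theta > 0$ at a common point $\bar z$ if each nonzero vector in $N_M(\bar z)$ makes an angle of at least $\theta$ with each nonzero vector in $-N_Q(\bar z)$.
}
\end{defn}

\noindent
This is a quantitative form of transversality. It guarantees local linear convergence of the iteration $z \leftarrow P_Q(P_M(z))$, as proved in \cite{LLM} when one set is super-regular and in \cite{DIL} in general; see also \cite{NR}. In all these results the rate is $1 - c\theta^2$, for a constant $c>0$. When $Q$ is prox-regular, as a hyperplane is, the argument of \cite{DL} gives any rate exceeding $\cos\theta$ per iteration, even if the projection onto $M$ is inexact.

With more structure one can do better. For two subspaces, suitably relaxed projections have rate $(1-\sin\theta)/(1+\sin\theta)$ \cite{FG}, and \cite{ZC} studies Chebyshev acceleration on manifolds. Smooth problems admit Newton-type methods \cite{SS}. For transversal semi-algebraic sets, the method of \cite{CD} converges superlinearly using projections alone.

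A short geometric argument, in the classical style of \cite{NY,CDHS}, suggests why general sets are different. Fix an angle $\theta < \frac{\pi}{4}$ and an integer $k \ge 1$. Let $Q$ be the hyperplane $\R^{2k} \times \{0\}$ in $\R^{2k} \times \R$, and think of the last coordinate as height. Given orthonormal vectors $e_1,\ldots,e_k \in \R^{2k}$, define
\[
h_j = \cos^j 2\theta, \qquad p_0 = 0, \qquad p_j = p_{j-1} + (h_{j-1} \sin 2\theta) e_j .
\]
Consider the curve that descends vertically to the point $(0,1)$ and then follows the $k$ segments joining the successive points $(p_j,h_j)$, the last segment being prolonged until it reaches $Q$. Let $M$ consist of this curve and its mirror image in $Q$. Each segment is inclined at angle $\theta$, so from any point of $M$ we can move both up and down, within $M$, at least that steeply. The two sets therefore meet at angle at least $\theta$.

Against a deterministic method, we can postpone choosing $e_j$ until after the $j$th query $(x_j,v_j)$, and then make it orthogonal to $x_1,\ldots,x_j$. By symmetry, suppose $v_j \ge 0$. For $i \ge j$, consider the point lying a fraction $u \ge 0$ along the $i$th segment, and denote its height by $h$. Its squared distance from the query is
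\[
|x_j - p_{j-1}|^2 + v_j^2 + h_{j-1}^2 - 4u(1-u) h_{i-1}^2 \sin^2\theta - 2hv_j .
\]
Every point of the curve below height $h_j$ is thus farther from the query than the midpoint of the $j$th segment. Hence the projection does not depend on the vectors still to be chosen, and the residual is at least $h_j$. We record the conclusion.

\begin{prop}
For any angle $\theta \in (0,\frac{\pi}{4})$ and any deterministic method making $k$ projection queries in $\R^{2k+1}$, there is a closed set $M$, meeting the hyperplane $Q$ at angle at least $\theta$, such that $\rho(0) \le 1$ and $\rho(z_k) \ge \cos^k 2\theta$.
\end{prop}

This bound is within a factor of about four, in the number of iterations, of the rate $\cos\theta$. However, it says nothing about local rates of convergence. Both the set and the dimension change with $k$, and since each of these sets is semi-algebraic, each problem can eventually be solved superlinearly. Our main result has neither defect.

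\begin{thm}[No acceleration] \label{main}
There is an absolute constant $C$ with the following property. For every sufficiently small $\theta > 0$, there is a random function $G \colon \R^{11} \to \R_+$, with $1$-Lipschitz gradient, such that the sets (\ref{sets}) have a single common point $\bar z$, meet there at angle at least $\theta$, and satisfy $\rho(0) \le 1$, and such that the queries of any method (Algorithm~\ref{method}) obey the following bounds.
\begin{enumerate}
\item[{\rm (a)}]
For each $k$, with probability at least $\frac{1}{2}$,
\[
\rho(z_j) \ge \exp(-2 - C\theta^2 k) \quad \mbox{for all}~ j \le k.
\]
\item[{\rm (b)}]
Almost surely, $\liminf_{k} \rho(z_k)^{1/k} \ge 1 - C\theta^2$.
\end{enumerate}
Furthermore, there is a sequence in $Q$ converging to $\bar z$ such that (b) still holds when the method is given any one of its terms as a starting point.
\end{thm}

\noindent
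By Fubini's theorem, for each method some fixed set $M$ therefore forces the rate in (b). Thus exact and inexact alternating projections are both optimal, up to a constant factor in the number of iterations. The constant $C$ that we obtain is very large, and we do not claim that twelve is the least possible dimension.

\section{From feasibility to smooth minimization}
The angle between the sets (\ref{sets}) is governed by the {\em Polyak--{\L}ojasiewicz inequality}
\begin{equation} \label{PL}
|\nabla G(x)|^2 ~\ge~ 2\mu\, G(x) \quad \mbox{for all}~ x.
\end{equation}
Indeed, suppose this inequality holds with $\mu = 2\tan^2\theta$, and that $G$ has a unique zero $\bar x$. At any boundary point $(x,v)$ of $M$ other than $\bar z = (\bar x,0)$, the normal cone is generated by the vector $(\nabla G(x),-2v)$. Since $v^2 = G(x)$, this vector makes an angle of at least $\theta$ with the vertical line $N_Q(\bar z)$. Regular normals at $\bar z$ itself are horizontal, because $M$ contains the vertical line through $\bar z$. Taking limits, we see that the sets meet at angle at least $\theta$. Clearly also $\rho(0)^2 \le G(0)$. Theorem~\ref{main} therefore follows from the next result, whose proof occupies the rest of the paper.

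\begin{thm} \label{smooth}
There is an absolute constant $C$ with the following property. For every sufficiently small $\mu > 0$, there is a random function $G \colon \R^{11} \to \R_+$, with $1$-Lipschitz gradient and a unique zero $\bar x$, satisfying $G(0) \le 1$ and inequality (\ref{PL}), such that for any method (Algorithm~\ref{method}) the errors
\[
E_k ~=~ \min\{ G(x_k) ,\, \rho(z_k)^2 \}
\]
obey the following bounds.
\begin{enumerate}
\item[{\rm (a)}]
For each $k$, with probability at least $\frac{1}{2}$,
\[
E_j \ge \exp(-4 - C\mu k) \quad \mbox{for all}~ j \le k.
\]
\item[{\rm (b)}]
Almost surely, $\liminf_k E_k^{1/k} \ge \exp(-C\mu)$.
\end{enumerate}
Furthermore, there is a sequence converging to $\bar x$ such that (b) still holds when the method is given any one of its terms as a starting point.
\end{thm}

Under inequality (\ref{PL}), each unit gradient step multiplies the value of $G$ by at most $1-\mu$ \cite{Polyak}. Yue, Fang and Lin \cite{YFL} proved a matching lower bound for finitely many steps, using a dimension that grows with their number. Part (b) shows that even the asymptotic rate cannot be improved.

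Part (a) has a further consequence. Set $\mu = 100\epsilon^2$. If $k \le 1/(C\mu)$, then with probability at least $\frac{1}{2}$ we have $|\nabla G(x_j)|^2 \ge 2\mu e^{-5} > \epsilon^2$ for all $j \le k$.

\begin{cor}[Stationary points] \label{stationary}
There is a constant $c>0$ with the following property. For every sufficiently small $\epsilon > 0$ and every randomized method using function values and gradients, there is a function $G \colon \R^{11} \to \R_+$, with $1$-Lipschitz gradient and $G(0) \le 1$, for which, with probability at least $\frac{1}{2}$, none of the first $c\epsilon^{-2}$ queries $x$ satisfies $|\nabla G(x)| \le \epsilon$.
\end{cor}

\noindent
Gradient descent finds such a point within about $2\epsilon^{-2}$ steps. Carmon, Duchi, Hinder and Sidford \cite{CDHS} proved that this order is optimal when the dimension grows polynomially in $1/\epsilon$. In low dimensions the picture is different. On a unit cube of fixed dimension the exponent is strictly less than two \cite{Vavasis,BM}, and in the whole plane the complexity is of order $\epsilon^{-1}$ \cite{HZ}. (Deterministic methods that are denied function values are slow even on the line \cite{CBS}.) The least dimension in which Corollary~\ref{stationary} holds thus lies between three and eleven.

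\section{A random path} \label{path section}
Like the lower bounds in \cite{Aldous,Vavasis,BM}, ours hides a long valley along a random path. In a fixed dimension, the difficulty is that the valley's walls give its course away. Smoothness forces a valley of depth $H$ to have width at least of order $\sqrt H$, and a method can follow it in strides of that length without ever visiting the floor.

To prevent this, we cover each stretch of the valley by a nearly flat {\em shield}, wide in one group of coordinates and narrow in another. Beneath the shield, the path moves the wide coordinates to new random values. The next shield is narrow in exactly those coordinates, so a method is unlikely to find it without first learning their values. To learn them, it must follow the path beneath the current shield, where the same device recurs at a smaller scale.

We write points of $\R^{11}$ as $(t,y)$, where $y = (y^1,y^2) \in \R^5 \times \R^5$, and we call $t$ the {\em time} and $y^1,y^2$ the two {\em registers}. Set $D = 10^{-5}/\mu$. The construction involves an absolute constant $\bar S$, and every numerical inequality below holds once we choose first $\bar S$, and then $D$, sufficiently large. Define
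\[
\ell(t) = \frac{\max\{-t,0\}}{D} \quad \mbox{and} \quad g(t) = D\ell(t)^2,
\]
so $g' = -2\ell$. The floor of the valley will have height $g(t)$ at time $t$. We measure intervals $[t^-,t^+] \subset (-\infty,0)$ by their {\em size}
\[
\int_{t^-}^{t^+} \frac{dt}{\ell(t)} ~=~ D \log \frac{t^-}{t^+},
\]
as well as by their ordinary length.

We next define certain intervals, called {\em blocks}. The {\em roots} are the blocks
\[
[-D^{-m} , -D^{-m-0.001}] \qquad (m=0,1,2,\ldots),
\]
each of size $0.001 D \log D \ge D$. A block of size $S \le \bar S$ is a {\em leaf}, and we call the whole of it its {\em tail}. A block of size $S > \bar S$ is {\em composite}. We cut it into consecutive closed intervals: a {\em head} of size $S/\log S$, then $\lceil S^{0.295} \rceil$ {\em children} of equal size, and finally a {\em tail} of size $S/\log S$. The children are again blocks, with size between $\frac{1}{2}S^{0.705}$ and $S^{0.705}$. Thus every block has size at least one, and every block other than a root has size at most $D$. The {\em ancestors} of a block are its parent, its parent's parent, and so on up to a root. The {\em successor} of a child is the next child, or the parent's tail if there is none.

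For a block $B = [t^-,t^+]$ of size $S$, let $\ell_B = \ell(t^-)$, and define the {\em amplitude}
\[
A_B ~=~
\left\{
\begin{array}{ll}
S^{0.701} \ell_B & \mbox{if $B$ is composite} \\
0 & \mbox{if $B$ is a leaf.}
\end{array}
\right.
\]
Suppose $B$ is composite. Throughout $B$ we have $\ell \ge e^{-S/D}\ell_B \ge S^{-0.001}\ell_B$. Hence the heads and tails of $B$ and of its children all have length at least
\begin{equation} \label{long}
\frac{S^{0.704}}{2\log S}\, \ell_B ~\ge~ 600 A_B.
\end{equation}
Since $0.701 \times 0.705 < \frac{1}{2}$, any child $C$ of $B$ satisfies
\begin{equation} \label{small}
20 A_C ~\le~ \sqrt{S}\, \ell_B ~\le~ \tfrac{1}{3} A_B.
\end{equation}
The same holds if $B$ is a root and $C$ is the next root, because then $A_C = A_B/D$.

Having made these subdivisions, we prolong the tail of each root up to time zero. From now on, therefore, each root has $t^+ = 0$, and its tail contains all later roots. We leave unchanged the number $S$ attached to it, and roots still have no parent. Every composite block satisfies
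\begin{equation} \label{length}
t^+ - t^- ~\le~ \min\{S,D\}\, \ell_B .
\end{equation}

Assign to each block $B$ an index $r(B) \in \{1,2\}$, as follows. Roots have index $1$. The indices of the children of $B$ alternate, and the index of the last child differs from $r(B)$. Thus the successor of a child $C$ is either a block whose index differs from $r(C)$ or the tail of such a block.

The only randomness in the construction is the following. Each child $C$ of each composite block $B$ has a {\em key} $\kappa_C$, uniformly distributed on the ball of radius $A_B$ centered at zero in $\R^5$, and all keys are independent.

We now define a continuous path $\gamma = (\gamma^1,\gamma^2)$, writing $c_B = \gamma(t^-)$ for its position at the start of the block $B$. The path is zero until time $-1$, and moves only during the tails of blocks other than roots. (These tails have disjoint interiors.) During the tail of a child $C$ of $B$, the register $r = r(C)$ moves at constant velocity to the point $c_B^r + \kappa_C$, and the other register stays fixed.

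\begin{lem} \label{path}
Throughout the head and children of any composite block $B$, we have $|\gamma^r - c_B^r| \le 2A_B$ for $r=1,2$. The path $\gamma$ is Lipschitz, with constant $\eta = \frac{1}{200}$.
\end{lem}

\pf
We argue by induction, upward from the leaves. During a child $C$, the register $r$ strays at most $2A_C$ from its value at the start of $C$, except that if $r = r(C)$ it then moves along a segment to a point within $A_B$ of $c_B^r$. That exception occurs in every second child. Hence the register stays within $A_B + 4\max_C A_C \le 2A_B$ of $c_B^r$, by (\ref{small}). In particular, the distance travelled during the tail of a child is at most $3A_B$, so (\ref{long}) bounds the speed by $\eta$.
\finpf

\noindent
We extend $\gamma$ to time zero by continuity, and keep it constant thereafter.

\section{Shields}
The {\em shield} of a composite block $B = [t^-,t^+]$ is the compact convex set
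\[
\Delta_B = \big\{ (t,y) : t \le t^+ + 2A_B,~~ |y^r - c_B^r| \le \min\{t-t^-,R_B^r\} ~~(r=1,2) \big\}.
\]
Here $R_B^r = 20A_B$, with one exception: if $B$ has a parent $B'$ and $r = r(B)$, then $R_B^r = 10A_{B'}$, which is larger. We give the shield the height
\[
h_B(t) ~=~ g(t^-) + 6\ell_B^2 + \ell_B (t-t^-).
\]
It thus slopes back toward its {\em apex} $(t^-,c_B)$, which lies on the path.

A {\em source} is a pair $(u,h) \in \R^{11} \times \R$ of one of two kinds:
\[
\begin{array}{lll}
\mbox{a {\em floor source},} & u = (s,\gamma(s)) ~\mbox{with}~ s \le 0, & h = g(s); \\[3pt]
\mbox{a {\em shield source},} & u = (s,w) \in \Delta_B, & h = h_B(s).
\end{array}
\]
In either case, $h \ge g(s)$. A source {\em belongs} to an interval $J$ if it is a floor source with time in $J$, or lies on the shield of a block contained in $J$. The {\em inner} sources of $B$ are those belonging to one of its children or to its tail. They all have height $h \ge g(t^+)$.

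\begin{lem} \label{shields}
Any composite block $B = [t^-,t^+]$, of size $S$, has the following properties.
\begin{enumerate}
\item[{\rm (a)}]
If $t^- \le t \le t^+ + 2A_B$, then $|\gamma^r(t) - c_B^r| \le \frac{1}{2}\min\{t-t^-,R_B^r\}$ for $r=1,2$.
\item[{\rm (b)}]
On $\Delta_B$ we have $h_B \le 3D\ell_B^2$ and $h_B \le g(t^+) + 4S\ell_B^2$.
\item[{\rm (c)}]
For every inner source $(u,h)$ of $B$, the ball of radius $A_B$ around $u$ lies in $\Delta_B$.
\item[{\rm (d)}]
Suppose a source $((s,w),h)$ belongs to the successor $J$ of a child $C$ of $B$, and let $r = r(C)$. Then
\[
d_J(s) \le \sqrt{S}\,\ell_B \quad \mbox{and} \quad |w^r - c_B^r - \kappa_C| \le \sqrt{S}\,\ell_B .
\]
\end{enumerate}
\end{lem}

\pf
(a) The bound $\frac{1}{2}(t-t^-)$ follows from the Lipschitz property. For the other bound we use Lemma~\ref{path}. Suppose $B$ has a parent $B'$. Up to time $t^+$, the register $r(B)$ stays within $4A_{B'}$ of its starting value, and the other register stays within $2A_B$. In the remaining time, each moves at most $A_B$. If $B$ is a root, then each register stays within $2A_B$ until the next root starts, and all later motion adds at most $A_B$, by (\ref{small}).

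(b) Inequality (\ref{length}) gives $h_B \le g(t^-) + 2\min\{S,D\}\ell_B^2$. Now note that $g(t^-) = D\ell_B^2$ and $g(t^-) \le g(t^+) + 2S\ell_B^2$.

(c) By (\ref{long}), the head of $B$ is longer than $R_B^r + A_B$, for both $r$. Within distance $A_B$ of an inner source, the minimum in the definition of $\Delta_B$ therefore equals $R_B^r$. For floor sources the claim now follows from (a). Next, let $C$ be a composite child of $B$, or the next root if $B$ is a root. The shield $\Delta_C$ ends by time $t^+ + A_B$, and in each register it has center within $2A_B$ of $c_B^r$ and radius at most $10A_B$. Since $R_B^r \ge 20A_B$, the claim holds for the sources on $\Delta_C$. Applying the same inclusion repeatedly, we see that every remaining shield lies inside one of these sets $\Delta_C$.

(d) At the start of $J$, the register $r$ equals $c_B^r + \kappa_C$. If $J$ is a leaf, or the tail of a block other than a root, then this register is constant during $J$, and only floor sources belong to $J$. If $J$ is a composite child, then by (a) and (c) all sources belonging to $J$ lie in $\Delta_J$. Since $r \ne r(J)$, this shield has radius $20A_J$ in the register $r$, and it ends at time $2A_J$ after $J$, so we can apply (\ref{small}). Finally, if $J$ is the tail of a root, then the path is constant until the next root, to which the same reasoning applies.
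\finpf

Each root has only finitely many descendants. By (b) and (c), the shield sources of the $m$th root and its descendants converge, as $m \to \infty$, to the floor source $(\bar x,0)$, where $\bar x = (0,\gamma(0))$. The set of all sources is therefore closed, so we can define the {\em envelope}
\[
\phi(a) ~=~ \min \big\{ h + |a-u|^2 : (u,h) ~\mbox{a source} \big\} \qquad (a \in \R^{11}).
\]
It is nonnegative, and vanishes only at $\bar x$. We call a source {\em active} at $a$ if it attains the minimum, and we call $a-u$ its {\em displacement}. The next result explains the word ``shield''.

\begin{lem} \label{visible}
Let $B$ be a composite block of size $S$. If some inner source of $B$ is active at the point $a$, then every source active at $a$ has displacement of norm at most $3\sqrt{S}\,\ell_B$.
\end{lem}

\pf
Let $H = 4S\ell_B^2$, so $H < A_B^2$ by (\ref{small}). Suppose the inner source has displacement of norm $d$. If $d > A_B$, then by Lemma~\ref{shields}(c) some point of $\Delta_B$ lies at distance $d - A_B$ from $a$, so Lemma~\ref{shields}(b) gives
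\[
g(t^+) + d^2 ~\le~ \phi(a) ~\le~ g(t^+) + H + (d-A_B)^2 .
\]
This implies the contradiction $H \ge 2dA_B - A_B^2 > A_B^2$. Hence $a \in \Delta_B$, and so $\phi(a) \le g(t^+) + H$.

Now consider any active source, with displacement of norm $d'$. Its time is at most $t^+ + 2A_B + d'$, so its height is at least $g(t^+) - 2\ell_B(2A_B + d')$. We deduce
\[
(d')^2 ~\le~ H + 4\ell_B A_B + 2\ell_B d' ~\le~ 5S\ell_B^2 + 2\ell_B d',
\]
and the result follows.
\finpf

\section{The slope of the envelope}
We must check that the shields create no stationary points. The reason is simple. Close to the path, only the floor is active, and we can descend by moving forward in time. Elsewhere, we can descend by moving toward the path and slightly backward in time.

\begin{lem} \label{slope}
At any point $a$, any convex combination $\bar p$ of displacements of active sources satisfies $|\bar p|^2 \ge \phi(a)/(12000 D)$.
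\end{lem}

\pf
Write $a = (t,y)$ and $d = |y - \gamma(t)|$. Consider an active source $((s,w),h)$. Write its displacement as $p = (p_0,p^1,p^2)$, and let $q = |(p^1,p^2)|$. For a floor source, the Lipschitz properties of $\gamma$ and $\ell$ show
\begin{equation} \label{compare}
|q-d| \le \eta|p_0| \quad \mbox{and} \quad |\ell(s) - \ell(t)| \le \eta|p_0|.
\end{equation}
Furthermore, the time $s$ minimizes $g(s) + (t-s)^2 + |y-\gamma(s)|^2$ over $s \le 0$. Perturbing $s$ in each direction gives
\begin{equation} \label{floor}
p_0 \ge -\ell(s) - \eta q, \qquad \mbox{and} \qquad p_0 \le -\ell(s) + \eta q ~~\mbox{if}~ s<0.
\end{equation}

Suppose first that $d < \ell(t)$. Then $t<0$, and the floor source at time $t$ shows
\[
\phi(a) ~<~ (D+1)\ell(t)^2 .
\]
No shield source can be active. Indeed, given a composite block $B = [t^-,t^+]$, let $\sigma = \max\{t^- - t,0\}$. Then
\[
(D+1)\ell(t)^2 ~\le~ (D+1)\Big(\ell_B + \frac{\sigma}{D}\Big)^2 ~\le~ g(t^-) + 6\ell_B^2 + \sigma^2,
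\]
and every source on $\Delta_B$ gives a value at least as large as the right-hand side. We claim that each active floor source satisfies $p_0 \le -\frac{1}{2}\ell(t)$. If $s=0$, this holds because $p_0 = -D\ell(t)$. If $s<0$, it holds because (\ref{compare}) and (\ref{floor}) give $p_0 \le -(1-\eta)\ell(t) + 2\eta|p_0|$. Consequently $|\bar p|^2 \ge \frac{1}{4}\ell(t)^2 \ge \phi(a)/(8D)$.

Suppose from now on that $d \ge \ell(t)$. We claim that each active source satisfies
\begin{equation} \label{claim}
p_0 \ge -2q \quad \mbox{and} \quad \phi(a) \le 37 D|p|^2 .
\end{equation}
For a floor source, (\ref{compare}) gives $\ell(s) \le q + 2\eta|p_0| \le 2|p|$. Hence $h \le 4D|p|^2$, and (\ref{floor}) gives $p_0 \ge -(1+\eta)q - 2\eta|p_0|$, so the claim follows. An active source on a shield $\Delta_B$ cannot be at the apex, since the floor source at the same point is lower. We can therefore move it toward the apex, within $\Delta_B$, in a direction whose time component is $-1$ and whose register components each have norm at most one. First-order optimality then gives
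\[
\ell_B ~\le~ 2p_0 + 2\sqrt{2}\,q ~\le~ 2\sqrt{3}\,|p|.
\]
Hence $p_0 \ge -2q$, and Lemma~\ref{shields}(b) shows $h \le 36D|p|^2$, so again the claim follows.

Let $e^r$ be the unit vector in the direction $y^r - \gamma^r(t)$, or zero if that difference vanishes. We next show
\begin{equation} \label{align}
\ip{p^r}{e^r} ~\ge~ \tfrac{1}{2}|p^r| - 3\eta|p_0| \qquad (r=1,2).
\end{equation}
This is clear if $|p^r| \le 2\eta|p_0|$, so suppose not. The point $w^r$ is the projection of $y^r$ onto a ball, with some center $c$ and radius $R$, such that $|\gamma^r(s) - c| \le \frac{1}{2}R$. For a shield source this follows from Lemma~\ref{shields}(a), and for a floor source we take $R=0$. Thus $y^r - c$ is a positive multiple of $p^r$, and
\[
|\gamma^r(t) - c| ~\le~ \tfrac{1}{2}R + \eta|p_0| ~\le~ \tfrac{1}{2}(R + |p^r|) ~=~ \tfrac{1}{2}|y^r - c|.
\]
The angle between $p^r$ and $e^r$ is therefore at most $\frac{\pi}{6}$, which proves (\ref{align}).

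The vector $V = (\frac{1}{8},e^1,e^2)$ depends only on $a$, and has norm at most $\frac{3}{2}$. Using (\ref{claim}) and (\ref{align}), and considering the two signs of $p_0$ separately, we obtain
\[
\ip{p}{V} ~\ge~ \frac{p_0}{8} + \frac{q}{2} - 6\eta|p_0| ~\ge~ \frac{|p|}{12} ~\ge~ \frac{1}{12}\sqrt{\frac{\phi(a)}{37D}} .
\]
This lower bound passes to convex combinations, and the result follows.
\finpf

We now smooth the envelope, using the double regularization of Lasry and Lions \cite{LL}. Define
\begin{equation} \label{G}
G(x) ~=~ \tfrac{1}{4} \max_a \big\{ \phi(a) - 2|a-x|^2 \big\}.
\end{equation}
The function $\psi = |\cdot|^2 - \phi$ is a maximum of affine functions, and hence convex. The objective in (\ref{G}) equals $2|x|^2 - \psi(a) - |a-2x|^2$, so it is strongly concave in $a$, and its maximizer $a(x)$ is the image of $2x$ under the proximal map of $\frac{1}{2}\psi$. Standard properties of proximal maps \cite{VA} show that $a(\cdot)$ is continuous and that
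\[
\nabla G(x) ~=~ a(x) - x
\]
is $1$-Lipschitz, the reflected proximal map being nonexpansive. The subdifferential $\partial\psi(a)$ is the convex hull of the vectors $2u$, for sources $(u,h)$ active at $a$. The optimality condition for $a(x)$ therefore reads
\begin{equation} \label{gradient}
2\nabla G(x) ~\in~ \conv \big\{ a(x) - u : (u,h) ~\mbox{active at}~ a(x) \big\}.
\end{equation}

Clearly $\frac{1}{4}\phi(x) \le G(x) \le \frac{1}{4}\phi(a(x))$. Lemma~\ref{slope} now shows
\[
|\nabla G(x)|^2 ~\ge~ \frac{G(x)}{12000D} ~\ge~ 2\mu\, G(x),
\]
which is inequality (\ref{PL}). Every source $(u,h)$ satisfies $G(u) \le \frac{1}{4}h$. Hence $\bar x$ is the unique zero of $G$, and at the point $x^0 = (-1,0)$ we have $G(x^0) \le \frac{1}{4D}$. We postpone until the end of the proof a change of variables that moves $x^0$ to the origin.

Projections onto the set $M$ in (\ref{sets}) are also determined locally. The nearest points to $(x,v)$ are the points $(x',v')$, where $x'$ minimizes the function
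\begin{equation} \label{projection}
x' \mapsto |x'-x|^2 + \chi\big(G(x')\big), \quad \mbox{with}~ \chi(\tau) = \max\{\sqrt{\tau} - |v|,0\}^2,
\end{equation}
and $v'$ is a nearest number to $v$ satisfying $(v')^2 \ge G(x')$. The function $\chi$ is convex and continuously differentiable on $\R_+$, with derivative in $[0,1]$. It is thus a supremum of affine functions with slopes in $[0,1]$, so $\chi \circ G + \frac{1}{2}|\cdot|^2$ is convex. The function (\ref{projection}) is therefore strongly convex, and its minimizer satisfies
\begin{equation} \label{step}
|x'-x| ~\le~ \tfrac{1}{2}|\nabla G(x')|.
\end{equation}

\section{What a query reveals}
Number the leaves $1,2,3,\ldots$ in order of time, and let $t_i$ be the time at which leaf $i$ ends. Consider the floor sources with time at most $t_i$, together with the sources on the shields of blocks starting before $t_i$. Using only these sources, define $\phi_i$, $G_i$ and $M_i$ just as we defined $\phi$, $G$ and $M$. These objects depend only on the keys of blocks ending by time $t_i$, and
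\begin{equation} \label{lower}
G_i ~\ge~ \tfrac{1}{4}\phi_i ~\ge~ \tfrac{1}{4}g(t_i) \quad \mbox{everywhere.}
\end{equation}
The problems (\ref{G}) and (\ref{projection}) remain strongly concave and strongly convex when we replace $\phi$ by $\phi_i$ and $G$ by $G_i$, for the same reasons as before.

\begin{defn}
{\rm
Let $C$ be a child of a block $B$ of size $S$. Denote its successor by $J$, and let $r = r(C)$. The key $\kappa_C$ is {\em pending} at leaf $i$ if $B$ is an ancestor of that leaf and $C$ ends at or after time $t_i$. A point $x = (t,y)$ {\em guesses} the key $\kappa_C$ if
\[
d_J(t) \le 7\sqrt{S}\,\ell_B \quad \mbox{and} \quad |y^r - c_B^r - \kappa_C| \le 7\sqrt{S}\,\ell_B .
\]
}
\end{defn}

\noindent
By (\ref{long}) and (\ref{small}), any given time $t$ satisfies the first inequality for at most two children of $B$. Hence, for fixed values of $x$ and $c_B$, the probability that $x$ guesses the key of at least one child in any given collection of children of $B$ is at most
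\begin{equation} \label{guess}
2 \Big( \frac{7\sqrt{S}\,\ell_B}{A_B} \Big)^5 ~=~ 2 \cdot 7^5\, S^{-1.005}.
\end{equation}
We chose registers of dimension five to make this exponent less than $-1$.

\begin{lem} \label{reveal}
Consider a query $z = (x,v)$, where $x$ guesses no key pending at leaf $i$. Then $G = G_i$ near $x$, and $P_M(z) = P_{M_i}(z)$, and furthermore
\[
\min\{ G(x) ,\, \rho(z)^2 \} ~\ge~ \tfrac{1}{4}g(t_i).
\]
\end{lem}

\pf
Let $x'$ be either $x$ itself or the minimizer of the function (\ref{projection}), and let $a = a(x')$. In both cases (\ref{step}) holds, so $|a-x| \le \frac{3}{2}|\nabla G(x')|$.

Call a source {\em late} if it is a floor source with time at least $t_i$, or lies on the shield of a block starting at or after $t_i$. Each late source belongs to the successor of a block $C$ whose key is pending at leaf $i$, and so is an inner source of the parent $B$ of $C$. Suppose such a source $(u,h)$ is active at $a$, and denote the size of $B$ by $S$. Lemma~\ref{visible} and the inclusion (\ref{gradient}) give
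\[
|a-u| \le 3\sqrt{S}\,\ell_B \quad \mbox{and} \quad |\nabla G(x')| \le \tfrac{3}{2}\sqrt{S}\,\ell_B,
\]
so $|x-u| \le 6\sqrt{S}\,\ell_B$. By Lemma~\ref{shields}(d), the point $x$ then guesses $\kappa_C$, contrary to our assumption.

The late sources form a closed set, and none is active at $a$, so $\phi = \phi_i$ near $a$. For all points $x''$ near $x'$, the point $a(x'')$ is therefore a local maximizer, and hence a global one, of the concave function $\phi_i - 2|\cdot - x''|^2$. Thus $G = G_i$ near $x'$.

Taking $x' = x$ proves the first assertion. Taking the other choice of $x'$, we see that $x'$ locally minimizes the version of (\ref{projection}) defined by $G_i$. By strong convexity it is the unique global minimizer, so $P_M(z) = P_{M_i}(z)$. For this choice we also have $\rho(z)^2 \ge G(x')$, so the final inequality follows from (\ref{lower}).
\finpf

\noindent
Since $G$ and $G_i$ agree on a neighborhood of the query, higher derivatives, where they exist, would be of no more help to a method than the gradient.

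\section{Counting the queries}
Fix a method. After conditioning on its random choices, we can assume it is deterministic. We replay its run by the following procedure.

\begin{alg}[Replay]
{\rm
\begin{algorithmic}
\STATE
\STATE $i=1$ and $k=1$;
\LOOP
\IF{$x_k$ guesses no key pending at leaf $i$}
\STATE {\em mark} leaf $i$, and answer the query $z_k$ using $G_i$ and $M_i$;
\STATE increase $i$ and $k$ by one;
\ELSE
\STATE let $B$ be the largest block with a child whose pending key $x_k$ guesses;
\STATE declare $B$ {\em spoiled};
\STATE advance $i$ to the next leaf not descended from $B$;
\ENDIF
\ENDLOOP
\end{algorithmic}
}
\end{alg}

\noindent
By Lemma~\ref{reveal}, all the answers are correct. Moreover, if the $k$th marked leaf is leaf $i$, then
\begin{equation} \label{errors}
E_j ~\ge~ \tfrac{1}{4} g(t_i) \quad \mbox{for all}~ j \le k.
\end{equation}
It remains to show that most leaves are marked.

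\begin{lem} \label{marked}
Each leaf is marked with probability at least $\frac{3}{4}$, even conditionally on all the keys of blocks descended from earlier roots.
\end{lem}

\pf
Condition on those keys, and consider an ancestor $B$ of the leaf, of size $S$. Modify the replay so that it ignores all guesses of the keys of children of $B$. The two versions agree until the first such guess of a pending key, and $B$ cannot be spoiled unless one occurs.

In the modified replay, consider a leaf $i$ descended from $B$. Whether we visit this leaf, the query we test there, and the point $c_B$ all depend only on the keys of blocks ending before time $t_i$ and on the keys used in earlier tests. None of these is the key of a child of $B$ pending at leaf $i$. By independence, the bound (\ref{guess}) applies to this test. We visit each leaf at most once, and at most $S$ leaves descend from $B$. Hence $B$ is spoiled with probability at most $2 \cdot 7^5\, S^{-0.005}$.

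A leaf is marked unless one of its ancestors is spoiled. The sizes of these ancestors, in increasing order, satisfy
\begin{equation} \label{growth}
S_1 > \bar S \quad \mbox{and} \quad S_{j+1} \ge S_j^{1/0.705}.
\end{equation}
For large $\bar S$, we therefore have $2 \cdot 7^5 \sum_j S_j^{-0.005} \le \frac{1}{4}$.
\finpf

We next locate the leaves in time. By (\ref{growth}) we also have $\sum_j 2/\log S_j \le \frac{1}{2}$, so leaves account for at least half the size of any block. A block of size $S$ thus has at least $S/(2\bar S)$ leaves. The interval between the starts of consecutive roots has $1000$ times the size of a root, while the head and each child of a root have size at most $D$. Counting the roots and children completed before leaf $i$, we deduce that the interval $[-1,t_i]$ has size at most $2000\bar S i + 2D$. In other words,
\begin{equation} \label{position}
D g(t_i) ~=~ t_i^2 ~\ge~ \exp\Big( -4 - \frac{4000 \bar S\, i}{D} \Big).
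\end{equation}

\noindent{\bf Proof of Theorem~\ref{smooth}\ \ }
By Lemma~\ref{marked}, the expected number of unmarked leaves among the first $2k$ is at most $\frac{k}{2}$. By Markov's inequality, with probability at least $\frac{1}{2}$, at least $k$ of these leaves are marked. Inequalities (\ref{errors}) and (\ref{position}) then show
\[
4D E_j ~\ge~ \exp(-4 - C\mu k) \quad \mbox{for all}~ j \le k,
\]
where $C = 8 \cdot 10^8 \bar S$.

Every root has the same number of leaves, say $N$. The number of marked leaves descended from the $m$th root lies in $[0,N]$, and depends only on the keys associated with roots $0,1,\ldots,m$. Its conditional expectation, given the keys associated with the earlier roots, is at least $\frac{3}{4}N$. By the strong law for martingales with bounded increments, almost surely, at least half of the first $mN$ leaves are marked, for all large $m$. The $k$th marked leaf is therefore no later than leaf $2k+N$, for all large $k$, and we deduce
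\[
\liminf_{k \to \infty} E_k^{1/k} ~\ge~ \exp(-C\mu).
\]

The apex of the shield of the $m$th root depends only on the keys associated with earlier roots, and converges to $\bar x$ as $m \to \infty$. If the method is given this apex as a starting point, then we start the replay at the first leaf of the $m$th root, and the last argument applies as before.

Finally, replace $G$ by the function
\[
x ~\mapsto~ 4D\, G\Big( x^0 + \frac{x}{2\sqrt{D}} \Big),
\]
whose value at zero is at most one. This change preserves both the Lipschitz constant of the gradient and inequality (\ref{PL}). It transforms the sets (\ref{sets}) by a similarity, and multiplies the errors $E_k$ by $4D$. The result follows.
\finpf

For any fixed $k$, part (a) involves only finitely many roots. If we omit the remaining roots from the construction, then the set of sources is semi-algebraic, and hence so are $G$ and $M$. Thus part (a) of Theorems~\ref{main} and~\ref{smooth}, for each $k$, and also Corollary~\ref{stationary}, hold with semi-algebraic data. The superlinear convergence available for such sets \cite{CD} can therefore be delayed for arbitrarily long, with both the dimension and the bound on the angle held fixed.

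\end{document}
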